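\documentclass[11pt,twoside,letterpaper]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title{\bfseries\scshape The Camassa--Holm inverse problem for arbitrary data of
finite energy; explicit formulas and error bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The inverse spectral problem of the Camassa--Holm equation is solved on the whole
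energy space, with no assumption of discreteness, sign or additional decay. Every set
of nonzero reals with $\sum\lambda^{-2}<\infty$, together with arbitrary real
renormalized coupling constants, belongs to exactly one profile. That profile is a
uniform limit of explicit ratios of Hankel determinants. The proof uses orthogonal
polynomials and a comparison principle with sharp error bounds. As an application,
every conservative solution with initial data in $H^1(\R)$ is shown to resolve into
peakons in the $H^1$ norm.
\end{abstract}

\vspace{.08in}\noindent\textbf{AMS Subject Classification:} Primary 37K15;
Secondary 34A55, 37K40.

\section{Introduction}

Our aim is to carry the determinantal solution of the inverse problem for the
Camassa--Holm equation (CH) \cite{CH}
\begin{equation}\label{eq:CH}
u_t-u_{xxt}+3uu_x=2u_xu_{xx}+uu_{xxx}
\end{equation}
from finitely many peakons to all profiles of finite energy. The coefficient to be
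recovered is the momentum $m$ in the equivalent form
\begin{equation}
m_t+um_x+2u_xm=0,\qquad m=u-u_{xx}.
\end{equation}
For $u\in H^1(\R)$ it is only a distribution.

When $m$ is a finite sum of point masses, the masses and positions are expressed by
Hankel determinants. This is due to Beals, Sattinger and Szmigielski \cite{BSS}.
Mohajer and Szmigielski \cite{MS} derived the formulas for positive masses from
orthogonal polynomials on the real axis, and Eckhardt and Kostenko \cite{EKmp}
included collisions. Chang, Eckhardt and Kostenko \cite{CEK} extended them to
infinitely many peakons. Their method needs the moments of the spectral measure, which
exist only if $m$ begins on the left with isolated point masses.

Beyond discrete densities there are existence and uniqueness theorems without such
formulas. They assume that $m$ is a finite measure \cite{ET}, or exponentially
weighted decay at both ends \cite{E1} or at one end \cite{EKstep}, or that the
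eigenvalues satisfy $\sum|\lambda|^{-1}<\infty$ \cite{E2}. None of them covers a
general $u\in H^1(\R)$, for which one only has $\sum\lambda^{-2}<\infty$. (On the
other hand, \cite{EKstep,CEK} allow step-like profiles of infinite energy, which are
not treated here.)

We define coupling constants by regularized determinants and prove that the spectral
map is a bijection from the energy space onto a set of data with no constraint other
than $\sum\lambda^{-2}<\infty$ (Theorem \ref{thm:main}). The inversion formula is
Corollary \ref{cor:inv}. If $\sum|\lambda|^{-1}<\infty$ we also bound the error in
$u$, uniformly in space and time (Theorem \ref{thm:rate} and Remark \ref{rem:time}).
The splitting of solutions into peakons was conjectured by McKean \cite{McK} and
proved for integrable momentum in \cite{ET}. Theorem \ref{thm:resolution} proves it
for all initial data in $H^1(\R)$.

The new ingredients are the renormalization and the comparison principle of Theorem
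\ref{thm:compare}. The operator setting and a half-line uniqueness theorem are taken
from \cite{EKstring}. The idea of coupling two entire functions on the spectrum, and of
letting the coupling constants degenerate for large times, is due to Eckhardt and Teschl
\cite{ETc}. Proposition \ref{prop:orth} is a finite dimensional form of
\cite[Lemma 1]{E2}.

\section{CH inverse problem in the energy space}

As in \cite{E1}, the energy space $\D$ consists of the pairs $(u,\mu)$, with
$u\in H^1(\R)$ real and $\mu$ a finite Borel measure, such that
\[
\nu=\mu-(u^2+u'^2)\,dx\ge0 .
\]
Pairs with $\nu=0$ are just functions in $H^1(\R)$; the measure $\nu$ accounts for
energy concentrated in collisions. We put $m(h)=\int(uh+u'h')\,dx$ and study the
boundary value problem
\begin{equation}\label{eq:BVP}
\bigl(\tfrac14-D_x^2-zm-z^2\nu\bigr)\psi=0,\qquad \psi\in H^1(\R).
\end{equation}
For $\nu=0$ this is the problem of \cite{MS} after a rescaling of $x$ and $m$. The
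equation means that $B(\psi,h)=0$ for all $h\in H^1(\R)$, where
\[
B(f,h)=\int\bigl(f'h'+\tfrac14fh-zufh-zu'(fh)'\bigr)dx-z^2\int fh\,d\nu .
\]
In terms of the quasi-derivative $g=f'-zu'f$ we have
\begin{equation}\label{eq:B}
B(f,h)=\int\Bigl(gh'+\bigl[(\tfrac14-zu+z^2u^2)f-zu'g\bigr]h\Bigr)dx
-z^2\int fh\,d\mu .
\end{equation}
For a solution $f$, the pair $(f,g)$ therefore satisfies a linear first order system
whose coefficients are measures. By Gronwall's inequality a solution which vanishes on
a half-line is zero.

We give $H^1(\R)$ the inner product $\int(f'\bar h'+\frac14f\bar h)\,dx$, for which
the unit vector $e_x=e^{-|\cdot-x|/2}$ represents evaluation at $x$. The symbol
$\|\cdot\|_{H^1}$ keeps its usual meaning. On $\HH=H^1(\R)\oplus L^2(\nu)$ define a
bounded self-adjoint operator $T$ by
\[
\langle T(f_1,f_2),(h_1,h_2)\rangle
=m(f_1\bar h_1)+\int(f_2\bar h_1+f_1\bar h_2)\,d\nu .
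\]
Its nonzero eigenvalues are the numbers $1/\lambda$, where $\lambda$ runs over the
spectrum $\sigma$ of \eqref{eq:BVP}. The eigenvectors are
$(\psi_\lambda,\lambda\psi_\lambda)$, which we take real and of norm one. The next
lemma is essentially known (compare \cite{E1,EKdisc}).

\begin{lemma}\label{lem:HS}
$T$ is a Hilbert--Schmidt operator and $\tr T^2=2\mu(\R)$.
\end{lemma}
\begin{proof}
The embedding of $H^1(\R)$ into $L^2(\nu)$ has squared Hilbert--Schmidt norm
$\int\|e_x\|^2d\nu=\nu(\R)$, and it occurs twice in $T$. If $m=\sum m_j\delta_{x_j}$
is a finite sum, the remaining block is
$\sum m_j\langle\cdot,e_{x_j}\rangle e_{x_j}$. Its squared Hilbert--Schmidt norm is
$\sum m_im_je^{-|x_i-x_j|}=2\|u\|_{H^1}^2$. Such $u$ are dense in $H^1(\R)$, and the
block depends linearly and boundedly on $u$, so the identity holds for all $u$.
\end{proof}

We now cut the line at the \emph{base point} $0$. Quantities at another base point $x$
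are those of the pair translated by $-x$. With $e=(e_0,0)$ we have
$\HH=\HH_-\oplus\mathbb Ce\oplus\HH_+$, where the elements of $\HH_-$ vanish on
$[0,\infty)$ and those of $\HH_+$ vanish on $(-\infty,0)$. Note that
$T\HH_-\perp\HH_+$ and $\langle Te,e\rangle=2u(0)$. Let $T_\pm$ be the compression of
$T$ to $\HH_\pm$, and let $v_\pm$ be the component of $Te$ in $\HH_\pm$.

\medskip\noindent{\bf Notation:} We write $E(z)=(1-z)e^z$. A \emph{canonical product}
is a function $\prod E(zt_i)$ with real $t_i$ and $\sum t_i^2<\infty$. The regularized
determinant $\det_2(I-zT)$ is the canonical product over the eigenvalues of $T$. We set
\begin{gather*}
W(z)={\det}_2(I-zT),\qquad \Phi_\pm(z)={\det}_2(I-zT_\pm),\\
G(z)=\langle(I-zT)^{-1}e,e\rangle,\qquad
M_\pm(z)=\langle(I-zT_\pm)^{-1}v_\pm,v_\pm\rangle,\\
N_\pm(z)=\tfrac12-zu(0)-z^2M_\pm(z),\qquad Y_\pm=\Phi_\pm\,(1,\pm N_\pm)^T .
\end{gather*}
The form $B$ with all integrals restricted to $[0,\infty)$ is denoted by $B_+$.

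\begin{lemma}\label{lem:forward}
The zeros of $W$ and of $\Phi_\pm$ are simple, and those of $\Phi_\pm$ are exactly the
poles of $M_\pm$. The vectors $Y_\pm$ are entire and never zero, and
\begin{equation}\label{eq:GW}
G=\frac1{N_-+N_+}=e^{2u(0)z}\frac{\Phi_-\Phi_+}{W},\qquad
\det(Y_-,Y_+)=e^{-2u(0)z}W .
\end{equation}
For nonreal $z$ we have $(I-zT)^{-1}e=(f,zf)$, where $f$ is the only function in
$H^1(\R)$ with $B(f,h)=h(0)$ for all $h$. It satisfies $f(0)=G(z)$ and
\begin{equation}\label{eq:Bplus}
B_+(f,h)=N_+(z)G(z)h(0).
\end{equation}
\end{lemma}
\begin{proof}
Solving $(I-zT)F=e$ block by block gives $1/G=N_-+N_+$ and
\[
F=G\bigl(e+z(I-zT_-)^{-1}v_-+z(I-zT_+)^{-1}v_+\bigr).
\]
The Schur complement $N_-+N_+$ is also the perturbation determinant of $T$ relative to
$T_-\oplus0\oplus T_+$. The perturbation has finite rank and trace $2u(0)$, which
gives \eqref{eq:GW}.

An eigenvector of $T_\pm$ with nonzero eigenvalue cannot be orthogonal to $v_\pm$,
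since it would be an eigenvector of $T$ vanishing on a half-line. Hence these
eigenvalues are simple and each produces a pole of $M_\pm$. This proves the statements
about $\Phi_\pm$ and $Y_\pm$. At a common pole the residues of $M_-$ and $M_+$ have
the same sign, so $1/G$ has a pole at every zero of $\Phi_-\Phi_+$. As the poles of
$G$ are simple, \eqref{eq:GW} shows that the zeros of $W$ are simple.

The description of $F$ by $B$ restates the definition of $T$. It implies
$B_+(f,h)=0$ when $h(0)=0$, so it suffices to check \eqref{eq:Bplus} for $h=e_0$. We have
\[
\int_0^\infty(f'e_0'+\tfrac14fe_0)\,dx=\tfrac12G,\qquad
\int_0^\infty\bigl(ue_0^2+u'(e_0^2)'\bigr)dx=u(0).
\]
If $F_+$ is the component of $F$ in $\HH_+$, it follows that
$B_+(f,e_0)=\frac12G-zu(0)G-z\langle F_+,v_+\rangle=N_+G$.
\end{proof}

By the spectral theorem
\begin{equation}\label{eq:G}
G(z)=p_\infty+\sum_{\lambda\in\sigma}\frac{p_\lambda}{1-z/\lambda},\qquad
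p_\infty,\,p_\lambda\ge0,\quad p_\infty+\sum p_\lambda=1,
\end{equation}
where $p_\lambda=\psi_\lambda(0)^2$. Thus $zG$ is a Herglotz function, that is, it
maps the upper half-plane into itself, and $2u(0)=G'(0)=\sum p_\lambda/\lambda$.

For $\lambda\in\sigma$ the nonzero vectors $Y_\pm(\lambda)$ are parallel. We define
the \emph{renormalized coupling constant} $\kappa_\lambda\in\R$ by
\begin{equation}\label{eq:kappa}
|Y_-(\lambda)|=e^{\kappa_\lambda}|Y_+(\lambda)| ,
\end{equation}
so that in particular $|\Phi_-(\lambda)|=e^{\kappa_\lambda}|\Phi_+(\lambda)|$. We call
$(\sigma,\kappa)$ the \emph{spectral data} of $(u,\mu)$. By Lemmas \ref{lem:HS} and
\ref{lem:forward},
\begin{equation}\label{eq:trace}
\sum_{\lambda\in\sigma}\lambda^{-2}=2\mu(\R).
\end{equation}

We shall use the following case of the main theorem of \cite{EKstring}. Let
$w\in L^2_{\rm loc}[0,\infty)$ be real and let $\beta\ge0$ be a locally finite measure
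on $[0,\infty)$. For nonreal $z$ there are a unique function $F$, with $F(0)=1$,
$F'\in L^2$ and $F\in L^2(\beta)$, and a unique number $M(z)$ such that
\begin{equation}\label{eq:string}
z^2M(z)H(0)+\int_0^\infty\bigl(F'H'+zw(FH)'\bigr)dy-z^2\int FH\,d\beta=0
\end{equation}
for all compactly supported $H\in H^1[0,\infty)$. The Weyl function $zM(z)$ determines
$w$ and $\beta$.

\begin{lemma}\label{lem:half}
If two pairs in $\D$ satisfy $\tilde u(0)=u(0)$ and $\tilde M_\pm=M_\pm\pm\alpha$ for
a real constant $\alpha$, then they coincide.
\end{lemma}
\begin{proof}
As in \cite{EKac}, substitute $y=e^x-1$, $F=e^{x/2}f/G$ and $H=e^{x/2}h$. Let
$w=-(u+u')e^{-x}$, and let $\beta$ be the image of $e^{-x}\nu|_{[0,\infty)}$.
Integration by parts gives
\begin{align*}
\frac1G\int_0^\infty(f'h'+\tfrac14fh)\,dx&=\tfrac12H(0)+\int_0^\infty F'H'\,dy,\\
\frac1G\int_0^\infty\bigl(ufh+u'(fh)'\bigr)dx&=u(0)H(0)-\int_0^\infty w(FH)'\,dy .
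\end{align*}
So \eqref{eq:Bplus} becomes \eqref{eq:string} with $M=M_+$. By reflection $M_-$ arises
in the same way from the left half-line, with a measure $\beta$ that has no atom at $0$.

We may assume $\alpha\ge0$. Adding $\alpha\delta_0$ to $\beta$ adds $\alpha$ to $M$.
Hence $M_-=\tilde M_-+\alpha$ and uniqueness force $\alpha=0$. Now $M_\pm$ determine
$\nu$, and $u\pm u'$ for $\pm x>0$. Together with $u(0)$ this determines the pair.
\end{proof}

We say that $(u_j,\mu_j)\to(u,\mu)$ \emph{weakly} if $u_j\to u$ weakly in $H^1(\R)$
and $\mu_j\to\mu$ vaguely. A sequence in $\D$ with $\mu_j(\R)$ bounded has a weakly
convergent subsequence, and the limit lies in $\D$ by lower semicontinuity. From now
on spectra are enumerated so that $|\lambda_1|\le|\lambda_2|\le\cdots$, and
\[
\sigma_n=\{\lambda_j\in\sigma:j\le n\},\qquad J=(-|\lambda_1|,|\lambda_1|).
\]

\begin{lemma}\label{lem:limit}
Let $\sum_{\lambda\in\sigma}\lambda^{-2}<\infty$ and let $(u_j,\mu_j)\to(u,\mu)$
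weakly. Suppose that the spectra of $(u_j,\mu_j)$ lie in $\sigma$, that each
$\lambda\in\sigma$ belongs to them for large $j$, and that
$\kappa^j_\lambda\to\kappa_\lambda\in[-\infty,\infty]$. Put
\[
R_\pm(z)=\prod_{\kappa_\lambda=\pm\infty}E(z/\lambda).
\]
Then the spectrum of $(u,\mu)$ consists of the $\lambda$ with $\kappa_\lambda$ finite,
and its coupling constants are $\kappa_\lambda+\log|R_+(\lambda)/R_-(\lambda)|$. If all
$\kappa_\lambda$ are finite and $\sum|\lambda|^{-1}<\infty$, then also
$\tr T^j_\pm\to\tr T_\pm$.
\end{lemma}
\begin{proof}
We may pass to subsequences freely. In particular we assume that $\mu_j|_{[0,\infty)}$
converges vaguely, necessarily to $\mu|_{[0,\infty)}+\alpha\delta_0$ with $\alpha$ real.

Fix a nonreal $z$ and take $f_j$ as in Lemma \ref{lem:forward}. These functions are
bounded in $H^1(\R)$ because $\|(I-zT^j)^{-1}\|\le|z|/|\operatorname{Im}z|$. Their
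quasi-derivatives $g_j$ are then bounded in $L^2$, and by \eqref{eq:B} they have
uniformly bounded variation on compact sets. So we may assume that $f_j\to f$ weakly
and locally uniformly, and by Helly's theorem that $g_j\to f'-zu'f$ in
$L^2_{\rm loc}$. For smooth compactly supported $h$ every term in \eqref{eq:B}
converges. Hence $B(f,h)=h(0)$ for the limit pair, and $G^j(z)\to G(z)$. The same
passage to the limit in \eqref{eq:Bplus}, together with \eqref{eq:GW}, gives
\[
\pm N^j_\pm(z)\to\pm N_\pm(z)-\alpha z^2 .
\]

The eigenvalues of the compression $T^j_\pm$, ordered by decreasing modulus, satisfy
$|t^j_i|\le|\lambda_i|^{-1}$. We may assume that each of them converges. Then
$\Phi^j_\pm$ tends to a canonical product $\Phi^*_\pm$ by dominated convergence. The
function $\Phi^j_\pm M^j_\pm$ is a combination of $\Phi^j_\pm$ and the functions
$\Phi^j_\pm/(1-zt^j_i)$ with nonnegative weights of sum
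$\|v^j_\pm\|^2\le\lambda_1^{-2}$. Since $|E(z)|\le e^{|z|^2/2}$, the vectors $Y^j_\pm$
are locally bounded. By Vitali's theorem they converge on all of $\mathbb C$ to
\[
Y^*_\pm=\hat R_\pm\begin{pmatrix}1&0\\-\alpha z^2&1\end{pmatrix}Y_\pm,\qquad
\hat R_\pm=\Phi^*_\pm/\Phi_\pm .
\]
As $Y_\pm$ has no zeros, $\hat R_\pm$ is entire and hence a canonical product. Taking
determinants, we get
\[
\prod_{\lambda\in\sigma}E(z/\lambda)=\hat R_-(z)\hat R_+(z)W(z).
\]
So each $\lambda\in\sigma$ is a simple zero of exactly one of the three factors, and
they have no other zeros.

Now let $j\to\infty$ in \eqref{eq:kappa}. If $\kappa_\lambda=\pm\infty$, then
$\hat R_\pm(\lambda)=0$. If $\kappa_\lambda$ is finite, then $\hat R_-$ and $\hat R_+$
can vanish at $\lambda$ only together, so neither does. Thus $\hat R_\pm=R_\pm$, and
$|Y_-^*(\lambda)|=e^{\kappa_\lambda}|Y_+^*(\lambda)|$ gives the coupling constants. If
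$R_\pm=1$, the nonzero limits of the $t^j_i$ are the nonzero eigenvalues of $T_\pm$,
and the last claim follows by dominated convergence.
\end{proof}

We turn to a finite set $\sigma$ with $n$ elements and put
$V(z)=\prod_{\sigma}(1-z/\lambda)$. A pair of real polynomials with $P_\pm(0)=1$ is
called \emph{admissible} if $G=P_-P_+/V$ has the form \eqref{eq:G}, or equivalently if
$zG$ is a Herglotz function. Then $P_-P_+$ has at most $n$ zeros, all real and outside
$J$, so the admissible pairs form a compact set. For such a pair we put
\[
A=P_+'(0)-P_-'(0),\qquad \Phi_\pm(z)=P_\pm(z)e^{-zP_\pm'(0)} ,
\]
and for $q\in\R^\sigma$ we consider the coupling condition
\begin{equation}\label{eq:coupling}
|P_-(\lambda)|=e^{q_\lambda}|P_+(\lambda)|,\qquad\lambda\in\sigma .
\end{equation}

A \emph{multipeakon} is a pair in $\D$ for which $m$ and $\nu$ are finitely supported
measures. It has solutions $\phi_\pm(z,x)$, polynomial in $z$, which equal
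$e^{\mp x/2}$ near $\pm\infty$. Its \emph{ordinary} constants $q_\lambda$ are defined
by $|\phi_-(\lambda,\cdot)|=e^{q_\lambda}|\phi_+(\lambda,\cdot)|$. By
\cite[Section 4]{EKmp}, every finite $\sigma\subset\R\setminus\{0\}$ and every
$q\in\R^\sigma$ belong to exactly one multipeakon.

Let $g_\pm$ be the left-continuous quasi-derivative of $\phi_\pm$. Integrating by parts
in \eqref{eq:Bplus} and in its analogue for $B-B_+$, we find
$\pm N_\pm=-g_\pm/\phi_\pm$ at any base point $x$. The vector $(\phi_\pm,-g_\pm)^T$
never vanishes, so $\phi_\pm(\cdot,x)$ and $\Phi_\pm$ have the same zeros, with
multiplicity. Consequently
\[
P_\pm(z)=e^{\pm x/2}\phi_\pm(z,x)=\det(I-zT_\pm)
\]
is an admissible pair, and its functions $G$ and $\Phi_\pm$ are those of Lemma
\ref{lem:forward}. It satisfies \eqref{eq:coupling} with the constants $q_\lambda-x$,
and
\begin{equation}\label{eq:kq}
\kappa_\lambda(x)=q_\lambda-x+\lambda A .
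\end{equation}

Let $\rho$ be the measure on $\sigma$ with masses
\begin{equation}\label{eq:rho}
\rho_\lambda=\frac{e^{q_\lambda}}{|\lambda V'(\lambda)|},
\end{equation}
let $\pi_0,\dots,\pi_{n-1}$ be its orthonormal polynomials, and let
$K_k(z)=\sum_{j<k}\pi_j(0)\pi_j(z)$.

\begin{proposition}[orthogonality]\label{prop:orth}
For each $q\in\R^\sigma$ exactly one admissible pair satisfies \eqref{eq:coupling},
and it depends continuously on $q$. Consider the polygonal line through
$K_0=0,K_1,\dots,K_n$, continued by the ray $K_n+\theta V$, $\theta\ge0$. Then $P_+$ is
the only polynomial on this line with value $1$ at $z=0$.
\end{proposition}
\begin{proof}
Existence has just been shown. For any solution,
$p_\lambda=-P_-(\lambda)P_+(\lambda)/(\lambda V'(\lambda))$ is nonnegative. Therefore
\begin{equation}\label{eq:signed}
P_-(\lambda)=-\lambda V'(\lambda)\rho_\lambda P_+(\lambda),\qquad
p_\lambda=\rho_\lambda P_+(\lambda)^2 .
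\end{equation}
Let $k=\deg P_+$, so that $\deg P_-\le n-k$. For a polynomial $r$ of degree less than
$k$, the residues of $rP_-/(zV)$ add up to zero, which says that
\[
\int rP_+\,d\rho=r(0).
\]
If $k<n$, this means $P_+=K_k+c\pi_k$, and
\[
K_k(0)+c^2=\int P_+^2\,d\rho=\sum p_\lambda\le1=K_k(0)+c\pi_k(0).
\]
Hence $c=\theta\pi_k(0)$ with $0\le\theta\le1$, and $P_+$ lies between $K_k$ and
$K_{k+1}$. If $k=n$, then $P_+=K_n+\theta V$ with
$\theta=1-K_n(0)=1-\sum p_\lambda\ge0$.

The value at $0$ increases strictly along every nondegenerate piece of the line, so
$P_+$ is unique. It determines $G$ by \eqref{eq:signed}, and then $P_-=VG/P_+$.
Continuity follows from uniqueness and compactness.
\end{proof}

Let $c_j=\int\lambda^jd\rho$ for $j\in\mathbb Z$, and let
$\Delta^l_k=\det[c_{l+i+j}]_{i,j=0}^{k-1}$, with $\Delta_0^l=1$ and $\Delta^l_{-1}=0$.
The next statement is a summed form of the formulas in \cite{BSS,MS,EKmp}. It remains
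valid at collisions.

\begin{proposition}\label{prop:finite}
The multipeakon with spectrum $\sigma$ and ordinary constants $q$ is given by
\begin{equation}\label{eq:finite}
u(x)=\frac{e^{-x}\Delta^{-1}_{k+1}+e^x\Delta^3_{k-1}}{2\Delta^1_k}
\quad\text{for}\quad
\frac{\Delta^0_{k+1}}{\Delta^2_k}<e^x\le\frac{\Delta^0_k}{\Delta^2_{k-1}},
\qquad 0\le k\le n,
\end{equation}
where $1/0=\infty$. If $\Delta^1_k=0$, the $k$th interval is empty.
\end{proposition}
\begin{proof}
By Cramer's rule $K_k(0)=\Delta^2_{k-1}/\Delta^0_k$. At the base point $x$ the measure
is $e^{-x}\rho$ and the kernels are $e^xK_k$. So the inequalities in \eqref{eq:finite}
place $P_+$ on the piece of the line that starts at $e^xK_k$. This piece is
nondegenerate exactly when $\Delta_k^1\neq0$. Put $Q=\pi_k/\pi_k(0)$, or $Q=V$ if
$k=n$, and define $S$ by $zS=K_k-K_k(0)Q$. Then $\deg S<k$ and $P_+=Q+e^xzS$.

For $\deg r<k$ we have $\int rQ\,d\rho=0$ and $\int\lambda rS\,d\rho=r(0)$. Hence
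\[
2u(x)=\sum\frac{p_\lambda}\lambda=e^{-x}\int\frac{P_+^2}\lambda\,d\rho
=e^{-x}\int\frac Q\lambda\,d\rho+e^xS(0).
\]
Cramer's rule, applied to the same two sets of conditions, gives
$\int\lambda^{-1}Q\,d\rho=\Delta^{-1}_{k+1}/\Delta^1_k$ as in \cite{MS}, and
$S(0)=\Delta^3_{k-1}/\Delta^1_k$.
\end{proof}

We write $A_\sigma(q)$ for the value of $A$ on the pair of Proposition
\ref{prop:orth}. For $z\in J$ the numbers $P_\pm(z)$ and $G(z)$ are positive, and we
put $\ell=\log(P_-(z)/P_+(z))$.

\begin{lemma}\label{lem:grad}
The functions $\ell$ and $A_\sigma$ are continuously differentiable in $q$, with
\begin{equation}\label{eq:grad}
\frac{\partial\ell}{\partial q_\lambda}=\frac{p_\lambda z}{(\lambda-z)G(z)},\qquad
\frac{\partial A_\sigma}{\partial q_\lambda}=-\frac{p_\lambda}\lambda .
\end{equation}
In particular $\frac d{dx}A_\sigma(q-x)=2u(x)$ for the multipeakon \eqref{eq:finite}.
\end{lemma}
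\begin{proof}
Vary one coordinate $q_\lambda$. The coefficients of the $K_k$ are rational in
$e^{q_\lambda}$. So, after removing finitely many values of $q_\lambda$, we are left
with intervals on which $P_\pm$ have constant degrees and are rational in
$e^{q_\lambda}$. On such an interval put $D=\dot P_-P_+-P_-\dot P_+$, where the dot
denotes $\partial/\partial q_\lambda$. Then $\deg D\le n$ and $D(0)=0$. Differentiating
\eqref{eq:signed}, we see that $D$ vanishes on $\sigma\setminus\{\lambda\}$ and that
$D(\lambda)=P_-(\lambda)P_+(\lambda)$. Therefore
\[
D(z)=\frac{p_\lambda zV(z)}{\lambda-z}.
\]
Since $\dot\ell=D/(P_-P_+)$ and $\dot A=-D'(0)$, we obtain \eqref{eq:grad} on these
intervals. The functions $\ell$, $A_\sigma$ and the right-hand sides of
\eqref{eq:grad} are continuous on $\R^\sigma$, so \eqref{eq:grad} holds everywhere.
\end{proof}

The derivatives in \eqref{eq:grad} depend on the sign of $\lambda$. After
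renormalization they all have one sign.

\begin{proposition}[monotonicity]\label{prop:mono}
For each $\kappa\in\R^\sigma$ the scalar equation
\begin{equation}\label{eq:a}
a=A_\sigma\bigl((\kappa_\lambda-a\lambda)_{\lambda\in\sigma}\bigr)
\end{equation}
has exactly one root. Hence exactly one admissible pair satisfies
$|\Phi_-(\lambda)|=e^{\kappa_\lambda}|\Phi_+(\lambda)|$ on $\sigma$. For this pair and
$z\in J$, the function
\[
L_\sigma(z;\kappa)=\log\frac{\Phi_-(z)}{\Phi_+(z)}
\]
is continuous in $\kappa$ and nondecreasing in every $\kappa_\lambda$.
\end{proposition}
\begin{proof}
By \eqref{eq:grad}, the left side of \eqref{eq:a} minus the right side has derivative
$p_\infty\ge0$ in $a$. If $p_\infty$ vanished on an interval, \eqref{eq:grad} would give
$d\ell/da=-z$ there, which is impossible because $P_-/P_+$ is rational in $z$. So the
difference is strictly increasing. As $A_\sigma$ is bounded, there is a unique root
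$a(\kappa)$, and it is continuous in $\kappa$. The derivative of the difference in
$\kappa_\lambda$ is $p_\lambda/\lambda$, which has a fixed sign. Hence $a$ is monotone
in each $\kappa_\lambda$. The condition on $\Phi_\pm$ is \eqref{eq:coupling} with
$q_\lambda=\kappa_\lambda-\lambda A$, and this proves the second claim.

Regard $L=\ell+zA_\sigma$ and $\kappa_\lambda=q_\lambda+\lambda A_\sigma$ as $C^1$
functions of $q$, and put
\[
\gamma_\lambda=\frac{p_\lambda z^2}{\lambda(\lambda-z)G(z)}\ge0 .
\]
By \eqref{eq:G} we have $\sum\lambda\gamma_\lambda=z-z/G$. With \eqref{eq:grad} this
gives
\[
\sum\gamma_\lambda\,d\kappa_\lambda
=\sum\Bigl(\gamma_\lambda+\frac{zp_\lambda}{\lambda G}\Bigr)dq_\lambda+z\,dA_\sigma
=d\ell+z\,dA_\sigma=dL .
\]
Let one $\kappa_\lambda$ increase while the others stay fixed. Since $a$ is continuous
and monotone, $q$ traces a rectifiable curve. Integrating the last identity along this
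curve shows that $L$ increases by $\int\gamma_\lambda\,d\kappa_\lambda\ge0$.
\end{proof}

We can now estimate the effect of one more eigenvalue. The bound involves neither the
coupling constants nor the number or spacing of the other eigenvalues. We use the same
letter for a vector in $\R^\sigma$ and for its restrictions.

\begin{theorem}[comparison]\label{thm:compare}
Let $\lambda_*$ be an element of largest modulus in the finite set $\sigma$, and let
$\sigma'=\sigma\setminus\{\lambda_*\}$. For all $\kappa,q\in\R^\sigma$ and $z\in J$,
\[
|L_\sigma(z;\kappa)-L_{\sigma'}(z;\kappa)|\le-\log E(z/\lambda_*),\qquad
|A_\sigma(q)-A_{\sigma'}(q)|\le\frac1{|\lambda_*|}.
\]
\end{theorem}
\begin{proof}
Let $\kappa_{\lambda_*}\to-\infty$ and take a limit point $(P_-,P_+)$ of the
corresponding admissible pairs. Then $P_-(\lambda_*)=0$, and
$(P_-/(1-z/\lambda_*),P_+)$ is admissible for $\sigma'$. Its renormalized constants are
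\[
\kappa'_\lambda=\kappa_\lambda-\log E(\lambda/\lambda_*)\ge\kappa_\lambda,
\]
because $\lambda/\lambda_*<1$ and $0<E\le1$ on $(-\infty,1)$. We apply Proposition
\ref{prop:mono} first to $\sigma$ and then to $\sigma'$:
\[
L_\sigma(z;\kappa)\ge\log E(z/\lambda_*)+L_{\sigma'}(z;\kappa')
\ge\log E(z/\lambda_*)+L_{\sigma'}(z;\kappa).
\]
Interchanging $P_-$ and $P_+$ shows that $L$ is odd in $\kappa$, and this gives the
upper bound.

Likewise $\lambda_*A_\sigma$ is nonincreasing in $q_{\lambda_*}$ by \eqref{eq:grad}.
Letting $q_{\lambda_*}\to-\infty$, we get
\[
\lambda_*A_\sigma(q)\le1+\lambda_*A_{\sigma'}(q+h),\qquad
h_\lambda=-\log(1-\lambda/\lambda_*).
\]
Since $h_\lambda$ has the sign of $\lambda/\lambda_*$, \eqref{eq:grad} gives
$\lambda_*A_{\sigma'}(q+h)\le\lambda_*A_{\sigma'}(q)$. The opposite bound follows
because $A$ is odd in $q$.
\end{proof}

This uniformity allows us to pass to infinite spectra.

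\begin{theorem}\label{thm:error}
Let $(u,\mu)\in\D$ have spectral data $(\sigma,\kappa)$. For all $n\ge0$ and $z\in J$,
\begin{equation}\label{eq:error}
\Bigl|\log\frac{\Phi_-(z)}{\Phi_+(z)}-L_{\sigma_n}(z;\kappa)\Bigr|
\le-\sum_{j>n}\log E(z/\lambda_j).
\end{equation}
If $\sum|\lambda|^{-1}<\infty$, put $A=\tr T_--\tr T_+$ and
$q_\lambda=\kappa_\lambda-\lambda A$. Then
\begin{equation}\label{eq:errorA}
|A-A_{\sigma_n}(q)|\le\sum_{j>n}|\lambda_j|^{-1}.
\end{equation}
\end{theorem}
\begin{proof}
For large $R$ let $P^R_\pm$ and $V^R$ be the products of $1-z/\zeta$ over the zeros
$\zeta\in[-R,R]$ of $\Phi_\pm$ and $W$ respectively. By \eqref{eq:GW}, the zeros and
poles of $zP_-^RP_+^R/V^R$ are those of the Herglotz function $zG$ in $[-R,R]$. They
are therefore simple and interlace. As the derivative at $0$ is $1$, this rational
function is again a Herglotz function. So $(P_-^R,P_+^R)$ is admissible for
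$\sigma\cap[-R,R]$, and $\Phi^R_\pm\to\Phi_\pm$ as $R\to\infty$.

At an eigenvalue $\lambda\in[-R,R]$, either both of $\Phi_\pm$ vanish or neither does.
In the first case put $\kappa^R_\lambda=\kappa_\lambda$, and in the second put
$\kappa^R_\lambda=\log|\Phi^R_-(\lambda)/\Phi^R_+(\lambda)|$. Then $(P_-^R,P_+^R)$ is
the pair of Proposition \ref{prop:mono} for $\kappa^R$, and
$\kappa^R_\lambda\to\kappa_\lambda$ for each $\lambda$. Removing the eigenvalues
outside $\sigma_n$ one at a time by Theorem \ref{thm:compare}, we get
\[
\Bigl|\log\frac{\Phi^R_-(z)}{\Phi^R_+(z)}-L_{\sigma_n}(z;\kappa^R)\Bigr|
\le-\sum_{j>n}\log E(z/\lambda_j).
\]
Since $L_{\sigma_n}$ is a continuous function of finitely many constants,
\eqref{eq:error} follows as $R\to\infty$. If $\sum|\lambda|^{-1}<\infty$, then
$A^R\to A$ and $\kappa^R_\lambda-\lambda A^R\to q_\lambda$, and \eqref{eq:errorA}
follows in the same way.
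\end{proof}

\begin{theorem}\label{thm:main}
The map $(u,\mu)\mapsto(\sigma,\kappa)$ is a bijection from $\D$ onto the set of all
$(\sigma,\kappa)$ with
\[
\sigma\subset\R\setminus\{0\},\qquad\sum_{\lambda\in\sigma}\lambda^{-2}<\infty,\qquad
\kappa\in\R^\sigma .
\]
\end{theorem}
\begin{proof}
The empty spectrum corresponds to the zero pair by \eqref{eq:trace}, so let
$\sigma\neq\emptyset$.

\emph{Existence.} Let $a_n$ be the root of \eqref{eq:a} for $\sigma_n$, and let
$(u_n,\mu_n)$ be the multipeakon with spectrum $\sigma_n$ and ordinary constants
$\kappa_\lambda-a_n\lambda$. By \eqref{eq:kq} its spectral data are
$(\sigma_n,\kappa)$. The energies are bounded by \eqref{eq:trace}, and by Lemma
\ref{lem:limit} every weak limit point has the data $(\sigma,\kappa)$.

\emph{Uniqueness.} Let two pairs have the same data. The right side of
\eqref{eq:error} tends to zero as $n\to\infty$, so
$\tilde\Phi_-/\tilde\Phi_+=\Phi_-/\Phi_+$ on $J$, and hence everywhere. By
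\eqref{eq:GW},
\[
\tilde G/G=e^{cz}(\tilde\Phi_+/\Phi_+)^2,\qquad c=2\tilde u(0)-2u(0).
\]
Thus $zG$ and $z\tilde G$ have the same sign on the real axis. A meromorphic Herglotz
function passes from negative to positive values at its zeros, and from positive to
negative values at its poles. So the two functions have the same zeros and poles.
Consequently the canonical products $\tilde\Phi_\pm$ and $\Phi_\pm$ coincide, and
$\tilde G=e^{cz}G$. The arguments of $zG$ and $z\tilde G$ stay in $(0,\pi)$ in the upper
half-plane, so $c=0$.

The two pairs therefore share $u(0)$, $\Phi_\pm$ and $M_-+M_+$. This fixes the residue
of $M_\pm$ at each pole which is not a pole of $M_\mp$. A common pole $\lambda$ belongs
to $\sigma$ by \eqref{eq:GW}, and there
\[
|Y_\pm(\lambda)|=\lambda^2|\Phi_\pm'(\lambda)|\,|\operatorname{res}_\lambda M_\pm| .
\]
The two residues have the same sign, their sum is known, and $\kappa_\lambda$ fixes
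their ratio. By the spectral theorem the residues determine $M_\pm$ up to an additive
constant. Hence $\tilde M_\pm=M_\pm\pm\alpha$, and Lemma \ref{lem:half} applies.
\end{proof}

The proof also yields the inversion formula.

\begin{corollary}\label{cor:inv}
Let $(u,\mu)\in\D$ have spectral data $(\sigma,\kappa)$. Let $a_n$ be the root of
\eqref{eq:a} for $\sigma_n$, and form the determinants $\Delta^l_k$ from the moments
\[
c_j=\sum_{\lambda\in\sigma_n}\lambda^je^{\kappa_\lambda-a_n\lambda}
\prod_{\lambda'\in\sigma_n\setminus\{\lambda\}}|1-\lambda/\lambda'|^{-1}.
\]
Then
\[
\boxed{\;u(x)=\lim_{n\to\infty}
\frac{e^{-x}\Delta^{-1}_{k+1}+e^x\Delta^3_{k-1}}{2\Delta^1_k},\qquad
\frac{\Delta^0_{k+1}}{\Delta^2_k}<e^x\le\frac{\Delta^0_k}{\Delta^2_{k-1}}\;}
\]
where the inequalities select $k=k(n,x)$. The convergence is uniform on $\R$, and it
holds in $H^1(\R)$ if $\nu=0$. The energy measures $\mu_n$ of these multipeakons
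converge to $\mu$ against bounded continuous functions. At the base point $x$ the
coupling constants of $(u,\mu)$ are
\begin{equation}\label{eq:shift}
\kappa_\lambda(x)=\kappa_\lambda-x+2\lambda\int_0^xu\,dy .
\end{equation}
\end{corollary}
\begin{proof}
By Proposition \ref{prop:finite}, the expression under the limit is the function $u_n$
of the last proof. By uniqueness the whole sequence $(u_n,\mu_n)$ converges weakly to
$(u,\mu)$. By \eqref{eq:trace}, $\mu_n(\R)$ increases to $\mu(\R)$, so the measures
$\mu_n$ are tight. Moreover $u_n(x)^2$ is at most the $\mu_n$-measure of either
half-line ending at $x$. Hence the locally uniform convergence of $u_n$ is uniform. If
$\nu=0$, then $\|u_n\|_{H^1}\le\|u\|_{H^1}$, so the weak convergence is strong.

Formula \eqref{eq:shift} holds for $u_n$ by \eqref{eq:kq} and Lemma \ref{lem:grad}. It
passes to the limit by Lemma \ref{lem:limit}.
\end{proof}

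Suppose now that $\sum|\lambda|^{-1}<\infty$. This is the case when $\nu=0$ and $m$ is
any finite signed measure, since then $T=\int\langle\cdot,e_x\rangle e_x\,dm$ is of
trace class. Equation \eqref{eq:a} is then not needed, and the error in $u$ can be
estimated.

\begin{theorem}\label{thm:rate}
Let $\sum|\lambda|^{-1}<\infty$, let $q$ be as in Theorem \ref{thm:error}, and let
$U_n$ be the multipeakon \eqref{eq:finite} with spectrum $\sigma_n$ and ordinary
constants $q$. Then for all $x$
\begin{gather}
-\sum_{j>n,\ \lambda_j<0}\frac1{|\lambda_j|}\le\int_{-\infty}^x(u-U_n)\,dy
\le\sum_{j>n,\ \lambda_j>0}\frac1{\lambda_j},\label{eq:rate1}\\
|u(x)-U_n(x)|\le3\Bigl(\mu(\R)\sum_{j>n}\frac1{|\lambda_j|}\Bigr)^{1/3},
\label{eq:rate2}
\end{gather}
where the integral converges as an improper integral.
\end{theorem}
\begin{proof}
Let $A(x)=\tr T_--\tr T_+$ at the base point $x$. Lemmas \ref{lem:grad} and
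\ref{lem:limit}, applied to the translates of $u_n$, give
$A(x)=A(0)+2\int_0^xu\,dy$. So $\kappa_\lambda(x)-\lambda A(x)=q_\lambda-x$ by
\eqref{eq:shift}. As $x\to-\infty$ the projection onto $\HH_+$ tends strongly to $I$,
and $A(x)\to-\tr T$. Therefore
\[
2\int_{-\infty}^xu\,dy=A(x)+\sum_j\frac1{\lambda_j},\qquad
2\int_{-\infty}^xU_n\,dy=A_{\sigma_n}(q-x)+\sum_{j\le n}\frac1{\lambda_j}.
\]
Now \eqref{eq:rate1} is \eqref{eq:errorA} at the base point $x$.

Put $f=u-U_n$ and $\varepsilon=\sum_{j>n}|\lambda_j|^{-1}$. By \eqref{eq:rate1} the
integral of $f$ over any interval has modulus at most $\varepsilon$, and
$\|f'\|_{L^2}^2\le4\mu(\R)$. Comparing $f(x)$ with the mean of $f$ over $[x,x+h]$, we get
\[
|f(x)|\le\varepsilon/h+2\sqrt{\mu(\R)h/3}.
\]
The choice $h^3=\varepsilon^2/\mu(\R)$, or $h\to0$ if $\varepsilon=0$, gives
\eqref{eq:rate2}.
\end{proof}

\begin{remark}
The bounds \eqref{eq:error} and \eqref{eq:rate1} cannot be lowered. For finite $\sigma$
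the first becomes an equality as all $\kappa_\lambda\to-\infty$, since then
$(P_-,P_+)\to(V,1)$. For positive spectrum the upper bound in \eqref{eq:rate1} is
attained as $x\to\infty$. We do not claim that the exponent in \eqref{eq:rate2} is
optimal. When $\sum|\lambda|^{-1}=\infty$ we have the rate \eqref{eq:error} for the
determinants, but no rate for $u$ itself.
\end{remark}

\begin{example}\label{ex}
Let $\sigma=\{\lambda\}$. Then $c_j=\lambda^je^q$, and \eqref{eq:finite} gives the
peakon
\[
u(x)=\frac1{2\lambda}e^{-|x-q|},\qquad \kappa=q-\sgn(q)\bigl(1-e^{-|q|}\bigr).
\]
In particular $\kappa=0$ places the peak at the origin.

Let $\sigma=\{-\lambda,\lambda\}$ and $\kappa=0$. Then $a=0$, both masses of $\rho$
equal $\frac12$, and the odd moments vanish. Formula \eqref{eq:finite} gives $u=0$.
This is the instant of a peakon--antipeakon collision, with
$\mu=\lambda^{-2}\delta_0$.

Let $\lambda_j=j^{2/3}$ for $j\ge1$, with any $\kappa$. Since $T\ge0$ we have $\nu=0$,
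and Corollary \ref{cor:inv} produces a function $u\in H^1(\R)$. Its momentum is not a
finite measure, because $T$ is not of trace class. This spectrum is excluded in
\cite{E2}, and also in \cite{E1}, where the convergence exponent is at most one.
\end{example}

\section{CH flow for large times}

We use two published facts. By \cite{BC}, equation \eqref{eq:CH} has a global
conservative solution for each $u_0\in H^1(\R)$, and convergence of the initial data in
$H^1(\R)$ implies locally uniform convergence of the solutions. By
\cite[Sections 2 and 5]{EKmp}, a conservative multipeakon keeps its spectrum, its
ordinary constants at time $t$ are $q_\lambda+t/(2\lambda)$, and $\nu=0$ outside a
discrete set of times.

\begin{theorem}\label{thm:resolution}
Let $u(x,t)$ be the conservative solution with initial data $u_0\in H^1(\R)$, and let
$\sigma$ be the spectrum of $u_0$, taken with $\nu=0$. There are positions
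$x_\lambda(t)=t/(2\lambda)+O(\sqrt t)$ such that, for every $n$,
\[
\limsup_{t\to\infty}\Bigl\|u(\cdot,t)-\sum_{\lambda\in\sigma_n}
\frac1{2\lambda}e^{-|\cdot-x_\lambda(t)|}\Bigr\|_{H^1}^2
\le\frac12\sum_{j>n}\lambda_j^{-2}.
\]
The right-hand side tends to zero as $n\to\infty$.
\end{theorem}
\begin{proof}
Let $\kappa$ be the coupling constants of $u_0$. Take the multipeakons of Corollary
\ref{cor:inv} and advance the $n$th one slightly in time, so that $\nu=0$ and its
coupling constants $\kappa^n_\lambda$ are within $1/n$ of $\kappa_\lambda$. By Lemma
\ref{lem:limit} and Theorem \ref{thm:main} these profiles still converge weakly to
$u_0$. Their norms are at most $\|u_0\|_{H^1}$, so they converge in $H^1(\R)$. The
solutions $u_n(x,t)$ which start from them therefore converge to $u(x,t)$ locally
uniformly.

By \eqref{eq:kq}, the coupling constants of $u_n$ at time $t$ and base point $x$ are
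\begin{equation}\label{eq:evol}
\kappa^n_\lambda-x+\frac t{2\lambda}+\lambda b_n(x,t),
\end{equation}
where $b_n$ is the increment of $A_{\sigma_n}$ between $(0,0)$ and $(x,t)$. By
\eqref{eq:grad},
\[
\partial_xb_n=2u_n,\qquad \partial_tb_n=-\frac12\sum\frac{p_\lambda}{\lambda^2}.
\]
Put $\mathcal E=\|u_0\|^2_{H^1}=\frac12\sum\lambda^{-2}$. Since
$\int p_\lambda\,dx=\int\psi_\lambda^2\,dx\le4$, we have
\[
|b_n(x,t)-b_n(y,t)|\le2\sqrt{\mathcal E|x-y|},\qquad
\int|\partial_tb_n|\,dx\le4\mathcal E .
\]
Estimate $b_n(0,t)$ along the path through $(0,0)$, $(y,0)$, $(y,t)$, $(0,t)$, and
average over $0\le y\le t^{2/3}$. This gives
\begin{equation}\label{eq:b}
|b_n(x,t)|\le C\bigl(|x|^{1/2}+t^{1/3}\bigr),
\end{equation}
with $C$ depending only on $\mathcal E$.

For fixed $t$ choose a subsequence along which $b_n(0,t)$ converges and the multipeakons
converge weakly, say to $(u(\cdot,t),\mu_t)$. Then $b_n(x,t)$ converges for every $x$
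to a limit $b(x,t)$, which is continuous in $x$ and obeys \eqref{eq:b}. By Lemma
\ref{lem:limit} the limit pair has spectrum $\sigma$, so
$\|u(\cdot,t)\|^2_{H^1}\le\mathcal E$. By \eqref{eq:evol} its coupling constants are
\[
\kappa_\lambda(x,t)=\kappa_\lambda-x+\frac t{2\lambda}+\lambda b(x,t).
\]

Fix $\lambda\in\sigma$, and let $R_\pm$ be the product of $E(z/\lambda')$ over the
$\lambda'\in\sigma$ with $\pm(1/\lambda'-1/\lambda)>0$. By \eqref{eq:b} and the
intermediate value theorem we can choose $x_\lambda(t)$ with
\[
\kappa_\lambda(x_\lambda(t),t)=\log|R_-(\lambda)/R_+(\lambda)|,
\]
and then $x_\lambda(t)=t/(2\lambda)+O(\sqrt t)$. For $\lambda'\ne\lambda$ it follows that
\[
\kappa_{\lambda'}(x_\lambda(t),t)
=\frac t2\Bigl(\frac1{\lambda'}-\frac1\lambda\Bigr)+O(\sqrt t)\to\pm\infty .
\]
Center the pair $(u(\cdot,t),\mu_t)$ at $x_\lambda(t)$ and let $t\to\infty$. By Lemma
\ref{lem:limit}, every weak limit point has spectrum $\{\lambda\}$ and coupling
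constant $0$. By Theorem \ref{thm:main} and Example \ref{ex} it is the peakon
$e^{-|x|}/(2\lambda)$. Hence $u(x_\lambda(t),t)\to1/(2\lambda)$.

Finally we expand the norm, as in \cite{CS}. The usual $H^1$ inner product of $f$ with
$e^{-|\cdot-y|}$ is $2f(y)$, so the squared norm in the theorem equals
\[
\|u(\cdot,t)\|_{H^1}^2-\sum_{\lambda\in\sigma_n}\frac2\lambda\,u(x_\lambda(t),t)
+\sum_{\lambda,\lambda'\in\sigma_n}
\frac{e^{-|x_\lambda(t)-x_{\lambda'}(t)|}}{2\lambda\lambda'} .
\]
Distinct positions separate as $t\to\infty$. The upper limit is therefore at most
$\mathcal E-\frac12\sum_{j\le n}\lambda_j^{-2}$.
\end{proof}

\begin{remark}\label{rem:time}
If $\sum|\lambda|^{-1}<\infty$, the convergence of traces in Lemma \ref{lem:limit}
shows that the pair $(u(\cdot,t),\mu_t)$ above has the ordinary constants
$q_\lambda+t/(2\lambda)$. The bounds in Theorem \ref{thm:rate} do not involve these
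constants. So \eqref{eq:rate1} and \eqref{eq:rate2} hold for all $x$ and $t$ at once,
with $U_n(x,t)$ the explicit conservative $n$-peakon solution.
\end{remark}

\end{document}
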